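\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\ft}{\mathfrak t}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{Andrews--Gordon and Bressoud Identities\\ for All Simply Laced Root Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We evaluate the Andrews--Gordon and Bressoud multiple series, and two
companion families, when the summation variables run over the root lattice of
an arbitrary root system of type A, D or E. At every level the result is an
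explicit theta series divided by a power of Euler's product. Four dual families
are evaluated as coset branching functions. Along the way we obtain new
fermionic formulas for the extended vacuum characters of affine
$\mathfrak{so}_m$, $\mathfrak{sp}_8$, $\mathfrak{sl}_8$ and
$\mathfrak{so}_{16}$.
\end{abstract}

\section{The Bailey Chain}

Write $(a)_L=(a;q)_L=(1-a)\cdots(1-aq^{L-1})$, with $1/(q)_L=0$ for $L<0$.
The iteration of Bailey's lemma \cite{Bailey} found by Andrews \cite{A84} can
be stated in bilateral form. If
\[
b(L)=\sum_{j\in\Z}\frac{a_j}{(q)_{L-j}(q)_{L+j}},
\]
then for every $k\geq1$
\begin{equation}\label{chain}
\sum_{L_1\geq\dots\geq L_k\geq0}
\frac{q^{L_1^2+\dots+L_k^2}\;b(L_k)}{(q)_{L_1-L_2}\cdots(q)_{L_{k-1}-L_k}}
=\frac1{(q)_\infty}\sum_{j\in\Z}q^{kj^2}a_j .
\end{equation}
Four pairs will concern us:
\[
\begin{array}{c|cccc}
 &\mathrm T&\mathrm B&\mathrm C&\mathrm D\\ \hline
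a_j&(-1)^jq^{(3j+1)j/2}&q^{j^2+j/2}&(-1)^jq^{j^2}&q^{j^2}\\[1mm]
b(L)&\dfrac1{(q)_L}&\dfrac1{(q^{1/2};q^{1/2})_{2L}}&\dfrac1{(q^2;q^2)_L}&
\displaystyle\sum_j\frac{q^{j^2}}{(q)_{L-j}(q)_{L+j}}
\end{array}
\]
The first three are in Slater's list \cite{Slater}, and the fourth is a
tautology. Pair T gives an Andrews--Gordon identity \cite{A74} and pair C gives
Bressoud's companion of even modulus \cite{Bressoud}. Pair D gives an identity
for the inverse Cartan matrix of type D \cite{KKMM,W07}.

Schilling and Warnaar \cite{SW} extended Bailey's lemma to higher level. Their
level-$n$ lemma is built on sums such as
\begin{equation}\label{LP}
\sum_{\substack{m\in\Z_{\geq0}^{n-1}\\ (C^{-1}m)_1\in\Z}}
\frac{q^{mC^{-1}m}}{(q)_{m_1}\cdots(q)_{m_{n-1}}},
\end{equation}
where $C$ is the Cartan matrix of A$_{n-1}$. By a theorem of Lepowsky and Primc
\cite{LP}, \eqref{LP} is the character of the level-$n$ parafermion algebra of
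$\mathfrak{sl}_2$. Ref.~\cite{SW} closes by asking for analogues of types D and
E, and for a passage from A$_1$ to higher rank. Here we take up the identities
that such a theory should produce, and evaluate \eqref{chain} for all four
pairs and every simply laced root system.

\section{Sums Attached to a Root System}

Let $R$ be a root system of type A, D or E, with rank $r$, Coxeter number $h$
and $N=rh/2$ positive roots. Let $\alpha_a$ be the simple roots, with
$|\alpha_a|^2=2$, let $\omega_a$ be the fundamental weights, and put
$\rho=\sum_a\omega_a$. The root lattice, the weight lattice and the set of
dominant weights are $Q$, $P$ and $P_+$. For $\beta\in Q$ and $\lambda\in P$ put
\[
(q)_\beta=\prod_a(q)_{(\beta,\omega_a)},\qquad
[q]_\lambda=\prod_a(q)_{(\lambda,\alpha_a)} .
\]
The same products in base $q^s$ are written $(q^s;q^s)_\beta$ and
$[q^s]_\lambda$. We write $\beta\geq0$ if all $(\beta,\omega_a)\geq0$.

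The analogue of the left side of \eqref{chain} is
\begin{equation}\label{S}
S_k(b;q)=\sum_{\substack{\beta_1\geq\dots\geq\beta_k\geq0\\ \beta_i\in Q}}
\frac{q^{(|\beta_1|^2+\dots+|\beta_k|^2)/2}\;b(\beta_k)}
{(q)_{\beta_1-\beta_2}\cdots(q)_{\beta_{k-1}-\beta_k}},
\end{equation}
and the four sequences become
\begin{gather*}
b_{\rm T}(\beta)=\frac1{(q)_\beta},\qquad
b_{\rm B}(\beta)=\frac1{(q^{1/2};q^{1/2})_{2\beta}},\qquad
b_{\rm C}(\beta)=\frac1{(q^2;q^2)_\beta},\\
b_{\rm D}(\beta)=\sum_{\delta\in Q}
\frac{q^{|\delta|^2/2}}{(q)_{\beta-\delta}(q)_{\beta+\delta}} .
\end{gather*}

The series $S_k(b_{\rm T};q)$ is the character of the level-$k$ principal
subspace of Feigin and Stoyanovsky \cite{FS,Georgiev,BK}. Stoyanovsky
\cite{Sto} evaluated it for $R={\rm A}_{2l}$. For ${\rm A}_{2l-1}$, Warnaar and
Zudilin \cite{WZ} conjectured a formula and proved it for $k=1$, and Creutzig
and Garner \cite{CG} proved it for all $k$. A Bailey chain with the kernel of
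\eqref{S} exists for every $R$ \cite{ASW,FFJMM}. However, it involves Toda
eigenfunctions that have no product form in general, and the sequences $a$
belonging to the four $b$'s are not known.

In the notation of Sun and Wang \cite{SunWang}, the four series are the Nahm
sums of the pairs $(R,{\rm T}_k)$, $(R,{\rm B}_k)$, $(R,{\rm C}_k)$ and
$(R,{\rm D}_{k+1})$. The second and fourth carry a parity restriction. Such
sums are expected to be modular, but that expectation does not say which
functions they are. Sun and Wang propose identifications in a number of cases,
and Wang and Wang \cite{WW} proved the one for $({\rm T}_1,{\rm D}_r)$.

The pairs $({\rm A}_k,R)$ were evaluated for all $R$ by Cherednik and Feigin
\cite{CF}. We need only their case $k=1$, which had been conjectured in
\cite{KKMM}. Let $\g$ be the simple Lie algebra of type $R$, and let $M$ be the
direct sum of the level-one standard $\hat\g$-modules. Then the space of
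$\g[t]$-invariants in $M\otimes M$, graded by $L_0$, has character
\begin{equation}\label{CF}
\ch\,(M\otimes M)^{\g[t]}=\sum_{\lambda\in P_+}\frac{q^{|\lambda|^2}}{[q]_\lambda}.
\end{equation}

\section{The Identities}

The answers are expressed through the Chevalley involution $\theta$ of $\g$. It
acts as $-1$ on the Cartan subalgebra $\h$, and $\theta(e_a)=-f_a$. Its fixed
subalgebra $\kk$ has dimension $N$:
\[
\begin{array}{c|ccccc}
R&{\rm A}_{m-1}&{\rm D}_m&{\rm E}_6&{\rm E}_7&{\rm E}_8\\ \hline
h&m&2m-2&12&18&30\\
\kk&\mathfrak{so}_m&\mathfrak{so}_m\oplus\mathfrak{so}_m&\mathfrak{sp}_8&
\mathfrak{sl}_8&\mathfrak{so}_{16}
\end{array}
\]

Identify $\h$ with $\h^*$, and let $\nu=-w_0$ be the opposition involution of
the Dynkin diagram. It is trivial for A$_1$, D$_{2l}$, E$_7$ and E$_8$. Put
$\ft=\h^\nu$ and $\Lambda=Q\cap\ft$, and let $W^\nu$ be the centralizer of $\nu$
in the Weyl group, acting on $\ft$. It is standard that $\theta$ is conjugate to
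\begin{equation}\label{second}
\nu\,\exp(\pi i\,{\rm ad}\,\rho).
\end{equation}

In this position $\ft$ is a Cartan subalgebra of $\kk$. The root system $R_0$ of
$\kk$ consists of the vectors $(\alpha+\nu\alpha)/2$ with
$\alpha\neq\nu\alpha$ and, except in type A$_{2l}$, the $\nu$-fixed roots of
even height. Let $\rho_0$ be its Weyl vector. Two facts are read off from the
table. First,
\begin{equation}\label{index}
\sum_{\alpha\in R_0^+}(\alpha,\delta)\,\alpha=(h/2-1)\,\delta
\qquad(\delta\in\ft).
\end{equation}
Second, the coroot lattice $Q_0^\vee$ of $\kk$ has index two in $\Lambda$,
except for $R={\rm A}_1$, where $Q_0^\vee=0$ and $\Lambda\cong\Z$. Hence
$\Lambda/Q_0^\vee$ has a unique character $\chi$ of order two.

Finally, group the positive roots according to the ray spanned by their
projection to $\ft$, and let $R_1^+$ be the set of sums of these groups. This is
a positive system with Weyl group $W^\nu$ and Weyl vector $\rho$. If $\nu=1$
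then $R_1^+=R^+$. For $\mu\in\Lambda$ and $\delta\in\ft$ define
\[
t(\mu)=\lim_{s\to1}\prod_{\alpha\in R_1^+}
\frac{\sin\frac{\pi s}2(\mu+\rho,\alpha)}{\sin\frac{\pi s}2(\rho,\alpha)},
\qquad
d(\delta)=\prod_{\alpha\in R_0^+}\frac{(\delta+\rho_0,\alpha)}{(\rho_0,\alpha)}.
\]

\begin{theorem}\label{main}
Let $R$ be of type {\rm A}, {\rm D} or {\rm E}, and let $k\geq1$. For
$(b,p)=(b_{\rm T},2k+h+1)$ and for $(b,p)=(b_{\rm B},2k+h)$,
\begin{equation}\label{TB}
S_k(b;q)=\frac1{(q)_\infty^N}\sum_{\gamma\in\Lambda}
t(p\gamma)\,q^{p|\gamma|^2/4+(\rho,\gamma)/2}.
\end{equation}
With $\kappa=k+h/2$,
\begin{align}
S_k(b_{\rm C};q)&=\frac1{(q)_\infty^N}\sum_{\gamma\in\Lambda}
(-1)^{2(\rho_0,\gamma)}\chi(\gamma)\,d(\kappa\gamma)\,
q^{\kappa|\gamma|^2/2+(\rho_0,\gamma)},\label{C}\\
S_k(b_{\rm D};q)&=\frac1{(q)_\infty^N}\sum_{\gamma\in\Lambda}
(-1)^{2(\rho_0,\gamma)}\,d(\kappa\gamma)\,
q^{\kappa|\gamma|^2/2+(\rho_0,\gamma)}.\label{D}
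\end{align}
\end{theorem}

For $R={\rm A}_1$ these are the four cases of \eqref{chain}. We know of no
earlier evaluation, valid for all $k$, of any of the four series in type D or E.

As a first example, take $R={\rm A}_2$. Then \eqref{D} reads
\[
S_k(b_{\rm D};q)=\frac1{(q)_\infty^3}\sum_{j\in\Z}(-1)^j
\bigl(1+(4k+6)j\bigr)\,q^{((2k+3)j+1)j/2}.
\]
For $k=1$ both sides begin $1+3q+18q^2+38q^3$.

Next take $R={\rm E}_8$, with $Q={\rm D}_8\cup({\rm D}_8+(\frac12)^8)$ and
$\rho_0=(7,6,\dots,0)$. Then \eqref{C} is the Bressoud identity
\[
S_k(b_{\rm C};q)=\frac1{(q)_\infty^{120}}\sum_{\gamma\in Q}(-1)^{2\gamma_1}\,
q^{\frac{|v|^2-140}{2k+30}}\prod_{i<j}\frac{v_i^2-v_j^2}{(8-i)^2-(8-j)^2},
\]
where $v=\rho_0+(k+15)\gamma$. For $k=1$ the right side begins
$1+120q+(7380-6435)q^2$. This agrees with the number, $945$, of vectors
$\beta\geq0$ with $|\beta|^2=4$.

The dual sums, in which the two diagrams are exchanged, run over dominant
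weights. Below, $x$ is a variable in the torus $\exp\ft$, so that $x^\mu$
depends only on $\mu+\nu\mu$, and $\CT$ is the constant term in $x$. With
$l=\dim\ft$, put
\begin{gather*}
\Theta(x;q)=\frac{\sum_{\mu\in P}x^\mu q^{|\mu|^2/2}}{(q)_\infty^r},\qquad
\Theta^-(x;q)=\frac{\sum_{\gamma\in\Lambda}\chi(\gamma)x^\gamma q^{|\gamma|^2/2}}
{(q)_\infty^l(-q)_\infty^{r-l}},\\
\Delta(x;q)=(q)_\infty^l\prod_{\alpha\in R_0^+}(x^{-\alpha})_\infty(qx^\alpha)_\infty.
\end{gather*}

\begin{theorem}\label{dual}
Let $R$ and $k$ be as in Theorem~\ref{main}.

{\rm(i)} Let $c(\lambda)=1/[q]_\lambda$ and $p=h+1$, or let
$c(\lambda)=1/[q^{1/2}]_\lambda$ and $p=h$. Then, with $\lambda_0=0$,
\begin{multline}\label{TBdual}
\sum_{\lambda_1,\dots,\lambda_k\in P_+}
\frac{q^{\frac12\sum_{i=1}^k|\lambda_i-\lambda_{i-1}|^2}\,c(\lambda_k)}
{[q]_{\lambda_1}\cdots[q]_{\lambda_{k-1}}}\\
=\frac1{(q)_\infty^{rk}}\sum\det(w)(-1)^{(\rho,y)}
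q^{p|\gamma|^2/4+(\rho,\gamma)/2+\frac12\sum_{i=1}^k|\mu_i|^2}.
\end{multline}
Here $y=w(\rho+p\gamma)-\rho$, the determinant is taken on $\ft$, and the sum on
the right is over all $w\in W^\nu$, $\gamma\in\Lambda$ and
$\mu_1,\dots,\mu_k\in P$ with $(1+\nu)(\mu_1+\dots+\mu_k)=y$.

{\rm(ii)} Let $C$ be the Cartan matrix of ${\rm D}_{k+1}$, with spinor nodes $k$
and $k+1$. Then
\begin{align}
\sum_{\lambda_1,\dots,\lambda_{k+1}\in P_+}
\frac{q^{\frac12\sum C_{ij}(\lambda_i,\lambda_j)}}
{[q]_{\lambda_1}\cdots[q]_{\lambda_{k+1}}}&=\CT\bigl(\Delta\,\Theta^{k+1}\bigr),
\label{Ddual}\\
\sum_{\substack{\lambda_1,\dots,\lambda_{k+1}\in P_+\\ \lambda_k=\lambda_{k+1}}}
\frac{q^{\frac12\sum C_{ij}(\lambda_i,\lambda_j)}}
{[q]_{\lambda_1}\cdots[q]_{\lambda_{k-1}}[q^2]_{\lambda_k}}
&=\CT\bigl(\Delta\,\Theta^k\Theta^-\bigr).\label{Cdual}
\end{align}
\end{theorem}

These are the sums of the pairs $({\rm T}_k,R)$, $({\rm B}_k,R)$,
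$({\rm D}_{k+1},R)$ and $({\rm C}_k,R)$.

The two theorems are proved together. In a tensor power of $M$ we consider an
algebra $\cK$ and its coset $\cC$, and replace each by its space of leading
terms. Each of the two spaces bounds the other from above, and the bounds turn
out to be attained. The only $q$-series identities used as input are
\eqref{chain} for pair D, the evaluation of \eqref{LP}, and \eqref{CF}. The idea
of degenerating an affine algebra to a principal subspace goes back to
\cite{Sto} and is also the basis of \cite{CG}.

\section{Leading Terms}

We use the lattice construction of level-one modules \cite{DL}. The vacuum
module is the lattice vertex algebra $V=V_Q$, and $M=V_P$. Fix $n\geq2$. The
space $M^{\otimes n}$ is spanned by vectors $Fe^\xi$. Here the \emph{charge}
$\xi$ lies in $P^n=P\otimes\Z^n$, and $F$ is a polynomial in the modes $b(-j)$,
with $b\in\h^n$ and $j\geq1$. The $L_0$-eigenvalue is $|\xi|^2/2+\deg F$. Put
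\[
E^-(b,z)=\exp\sum_{j\geq1}\frac{b(-j)}jz^j,\qquad
E^+(b,z)=\exp\Bigl(-\sum_{j\geq1}\frac{b(j)}jz^{-j}\Bigr).
\]

Each $\psi\in M^{\otimes n}$ has an intertwining operator $Y(\psi,z)$ on
$M^{\otimes n}$, which is the module action when $\psi\in V^{\otimes n}$
\cite[Ch.~12]{DL}. If $b_1,\dots,b_s\in\h^n$ have sum $\xi$, the usual
normal-ordered definition takes the form
\begin{multline}\label{Y}
Y\Bigl(\prod_jE^-(b_j,z_j)e^\xi,z\Bigr)\\
=\prod_jE^-(b_j,z+z_j)\prod_jE^+(b_j,z+z_j)\;e_\xi\prod_j(z+z_j)^{b_j(0)} .
\end{multline}
Both sides are expanded in nonnegative powers of the $z_j$. The operator $e_\xi$
commutes with the nonzero modes and sends $e^\eta$ to a nonzero multiple of
$e^{\xi+\eta}$.

For $w\in V^{\otimes n}$ and $\phi\in M^{\otimes n}$, call the pair $(w,\phi)$
\emph{regular} if $Y(w,z)\phi$ has no negative powers of $z$. For fixed $\phi$,
the $w$ with this property form a vertex subalgebra. By \eqref{Y}, and by
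skew-symmetry for the second pair,
\begin{equation}\label{reg}
\begin{gathered}
(e^\eta,Fe^\xi),\text{ or }(Fe^\xi,e^\eta),\text{ is regular}\\
\iff z^{(\xi,\eta)}E^+(\eta,z)F\text{ is a polynomial in }z,
\end{gathered}
\end{equation}
provided that the first member of the pair lies in $V^{\otimes n}$.

Let $(b_j)$ and $(b_j^*)$ be dual bases of a subspace $H\subset\h^n$. If
$\xi=\sum m_jb_j\in P^n$ with all $m_j\in\Z_{\geq0}$, let $\cP_b(\xi)$ be the
span of the coefficients of
\[
\prod_j\prod_{s=1}^{m_j}E^-(b_j,z_{js})\,e^\xi .
\]
For all other $\xi$ put $\cP_b(\xi)=0$. These are the charge components of a
lattice principal subspace \cite{MP}. The next lemma is in essence Kawasetsu's
duality theorem \cite{Kaw}.

\begin{lemma}\label{duality}
The space $\cP_b(\xi)$ is a tensor product over $j$ of graded spaces with
characters $1/(q)_{m_j}$, applied to $e^\xi$. Suppose that all $m_j$ are
integers and that $F$ involves only modes from $H$. Then $Fe^\xi\in\cP_b(\xi)$
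if and only if $z^{m_j}E^+(b_j^*,z)F$ is a polynomial in $z$ for every $j$.
\end{lemma}

\begin{proof}
Regard $b_j(-s)$ as the $s$th power sum in an alphabet $X_j$. Then $E^-(b_j,z)$
generates the complete symmetric functions of $X_j$. So the $j$th tensor factor
is spanned by the $h_\pi$, where $\pi$ is a partition with at most $m_j$ parts.

Also $E^+(b_j^*,z)=\sum_s(-z)^{-s}e_s^\perp$, where $e_s^\perp$ is adjoint to
multiplication by the elementary symmetric function $e_s(X_j)$. The stated
condition therefore says that $F$ is orthogonal to the ideal generated by the
$e_s(X_j)$ with $s>m_j$. This ideal is spanned by the monomial symmetric
functions with more than $m_j$ parts. Since the $h_\pi$ are dual to the monomial
functions, the claim follows.
\end{proof}

\begin{lemma}\label{product}
If $\cP_b(\xi)$ and $\cP_b(\xi')$ are nonzero, then $\cP_b(\xi+\xi')$ lies in
the span of the coefficients of $Y(w,z)w'$, for $w\in\cP_b(\xi)$ and
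$w'\in\cP_b(\xi')$.
\end{lemma}

\begin{proof}
Write $\xi=\sum c_j$ and $\xi'=\sum c'_s$ as sums of basis vectors, with
repetitions. Applying \eqref{Y} to the two generating series gives a nonzero
constant times
\[
\prod_{j,s}(z+z_j-z'_s)^{(c_j,c'_s)}\cdot
\prod_jE^-(c_j,z+z_j)\prod_sE^-(c'_s,z'_s)\,e^{\xi+\xi'}.
\]
A linear form on one $L_0$-eigenspace turns the second factor into a
polynomial. The first factor is an invertible series. So a form that kills all
coefficients of the product also kills those of the second factor. Now set
$z=0$.
\end{proof}

Fix a real linear function of the charge, called the \emph{height}. The
\emph{leading term} $\bar w$ of an $L_0$-eigenvector $w$ is its component of
greatest height. For an $L_0$-graded subspace $U$, let $\gr U$ be the span of
the leading terms of its eigenvectors. This is the associated graded space of
$U$ for the filtration by height. Since the $L_0$-eigenspaces are
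finite-dimensional and $Y$ adds charges, we have the following.

\begin{lemma}\label{lead}
{\rm(a)} An operator that preserves $U$, $L_0$ and the height has the same
graded trace on $U$ and on $\gr U$.

{\rm(b)} Each coefficient of $Y(\bar w,z)\bar\phi$ is zero or is the leading
term of the same coefficient of $Y(w,z)\phi$. In particular, if $U$ is closed
under $Y$ then so is $\gr U$, and if $(w,\phi)$ is regular then so is
$(\bar w,\bar\phi)$.
\end{lemma}

\section{Two Dual Pairs}

The algebra $\hat\g$ acts diagonally on $M^{\otimes n}$ at level $n$. The
involution $\theta$ extends to an automorphism of $V$. It permutes the level-one
modules, so it extends further to a linear involution of $M$ that is compatible
with the action of $V$. This extension sends $e^\mu$ to a multiple of
$e^{-\mu}$ and commutes with $\hat\kk$.

Let $\epsilon_1,\dots,\epsilon_n$ be the standard basis of $\Z^n$. We treat two
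cases in parallel.

\medskip\noindent
\emph{Case A.} Put $d_i=\epsilon_i-\epsilon_{i+1}$ for $1\leq i<n$, and let
$\cC=(M^{\otimes n})^{\g[t]}$. Let $L_n\subset V^{\otimes n}$ be the level-$n$
vacuum module generated by $1^{\otimes n}$, and let $\cK=L_n^{\h[t]}$ be its
parafermion subalgebra.

\medskip\noindent
\emph{Case D.} Add $d_n=\epsilon_{n-1}+\epsilon_n$, and let
$\cC=(M^{\otimes n})^{\kk[t]}$. To define $\cK$ we use a second lattice
realization of $V$, with respect to a Cartan subalgebra in which $\theta$ has
the form \eqref{second}. For $\gamma\in\Lambda$, let
$p_\gamma=(e^\gamma)^{\otimes n}$ in that realization. Let $\cK$ be the
subalgebra of $V^{\otimes n}$ generated by the diagonal $\kk$ and the
$p_\gamma$.

\begin{lemma}\label{K}
In case {\rm D} put $L^\gamma=U(\hat\kk)p_\gamma$.

{\rm(a)} We have $\cK=\bigoplus_{\gamma\in\Lambda/Q_0^\vee}L^\gamma$, and
$1\otimes\dots\otimes1\otimes\theta$ acts on $L^\gamma$ as $\chi(\gamma)$.

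{\rm(b)} For each $a$, the algebra $\cK$ contains a subalgebra
$\cK_a\subset V_{\Z\alpha_a}^{\otimes n}$ with character
$\sum_jq^{nj^2}/(q)_\infty$.

{\rm(c)} Every pair in $\cK\times\cC$ is regular.
\end{lemma}

\begin{proof}
Let $T_\gamma=e_\gamma^{\otimes n}$ in the second realization. Conjugation by
$T_\gamma$ is spectral flow by $\gamma\in\ft$, up to signs that depend only on
the $\ft$-weight. It therefore preserves $\hat\kk$, and
$T_\gamma L^\delta=L^{\gamma+\delta}$. Moreover
\begin{equation}\label{Yp}
Y(p_\gamma,z)=E^-(\gamma,z)E^+(\gamma,z)\,T_\gamma\,z^{\gamma(0)},
\end{equation}
where the modes $\gamma(j)$ are the diagonal ones and so belong to $\hat\kk$.
Hence $\sum_\gamma L^\gamma$ is stable under the generating fields of $\cK$, and
it equals $\cK$. Formula \eqref{Yp} also shows that $(p_\gamma,\phi)$ is regular
for $\phi\in\cC$. This proves (c).

The element $Z_a=-i(e_a-f_a)$ of $\kk$ is conjugate to the coroot $\alpha_a$
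inside the $\mathfrak{sl}_2$ of $\alpha_a$. Let $y_a^\pm$ be the root vectors of
this $\mathfrak{sl}_2$ with $[Z_a,y_a^\pm]=\pm2y_a^\pm$. They satisfy
$\theta y_a^\pm=-y_a^\pm$. The vectors $(y_a^\pm)^{\otimes n}$ generate a
subalgebra $\cK_a$ of $V_{\Z\alpha_a}^{\otimes n}$, isomorphic to the vertex
algebra of the lattice $\sqrt{2n}\,\Z$.

The connected group with Lie algebra $\kk$ preserves $\cK$. It conjugates $Z_a$
to some $\gamma_a\in\ft$, which is then a root of $\g$, and it takes $y_a^\pm$
to multiples of $e^{\pm\gamma_a}$. So $\cK_a\subset\cK$, which proves (b).

The module $L^0$ is an integrable highest weight module, or a Fock module if
$R={\rm A}_1$. So it is irreducible. For $\delta\in Q_0^\vee$ it contains an
extremal vector with $\ft$-weight $n\delta$ and $L_0$-eigenvalue
$n|\delta|^2/2$. By the Cauchy--Schwarz inequality, $p_\delta$ is the only such
vector in $V^{\otimes n}$, up to a scalar. Thus $L^\gamma$ depends only on
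$\gamma$ modulo $Q_0^\vee$.

The eigenvalue of $\theta$ on $e^\gamma$ defines a character of $\Lambda$, and
$1\otimes\dots\otimes\theta$ acts on $L^\gamma$ by this character. It is trivial
on $Q_0^\vee$ and equals $-1$ at $\gamma_a$, so it is $\chi$. For
$R\neq{\rm A}_1$ the two summands are separated by $\chi$. For $R={\rm A}_1$ the
summands have distinct $\ft$-weights. This proves (a).
\end{proof}

Statement (c) holds in case A as well, because $L_n$ is generated by $\g$. In
that case let $\cK_a\subset\cK\cap V_{\Z\alpha_a}^{\otimes n}$ be the
parafermion algebra of the $\mathfrak{sl}_2$ of $\alpha_a$.

From now on, charges refer to the original lattice realization. Let $(d_i^*)$ be
the basis dual to $(d_i)$ in the span of the $d_i$, and put
\[
u_{ai}=\omega_a\otimes d_i,\qquad v_{ai}=\alpha_a\otimes d_i^* .
\]
These are dual bases of a subspace $H$. In case D we have $H=\h^n$. In case A,
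$H$ is the orthogonal complement of the diagonal, and vectors of $\cK$ and $\cC$
involve only charges and modes from $H$. Define the height of $\xi$ to be
$(\xi,\rho\otimes\sum_id_i^*)$.

\begin{proposition}\label{gr}
In both cases,
\[
\gr\cK=\bigoplus_{\xi\in Q^n}\cP_v(\xi),\qquad
\gr\cC=\bigoplus_{\xi\in P^n}\cP_u(\xi).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: upper bound for $\cC$ in case A.}
The vector $e_a(-1)^i1^{\otimes n}$ of $L_n$ is a nonzero multiple of the sum of
all tensors with $e^{\alpha_a}$ in $i$ places and $1$ elsewhere. Its leading
term is a multiple of $e^\eta$, where
$\eta=\alpha_a\otimes(\epsilon_1+\dots+\epsilon_i)$, and $\eta-v_{ai}$ is
diagonal.

Let $\phi\in\cC$, and let $Fe^\xi$ be a charge component of $\bar\phi$. By
Lemma~\ref{lead} and \eqref{reg}, $z^{(\xi,v_{ai})}E^+(v_{ai},z)F$ is a
polynomial for all $a$ and $i$. The exponents $(\xi,v_{ai})=(\xi,\eta)$ are
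integers, so Lemma~\ref{duality} gives $Fe^\xi\in\cP_u(\xi)$.

\emph{Step 2: generators of $\cC$.}
For $n=2$ the bound of Step~1 has the character \eqref{CF}, so it is attained.
Hence for each $a$ there is a $\g[t]$-invariant $\psi_a\in M\otimes M$ with
leading term $e^{\omega_a}\otimes e^{-\omega_a}$. Its charges have the form
$(\mu,-\mu)$, of height $(\mu,\rho)$.

For $i<n$, let $\psi_{ai}$ be $\psi_a$ placed in the factors $i$ and $i+1$, with
$1$ elsewhere. In case D, let $\psi_{an}$ be $(1\otimes\theta)\psi_a$ placed in
the last two factors. It is $\kk[t]$-invariant because $\theta$ commutes with
$\hat\kk$. So every $\psi_{ai}$ lies in $\cC$. Its charges are $\mu\otimes d_i$,
of height $(\mu,\rho)$, and its leading term is a multiple of $e^{u_{ai}}$.

\emph{Step 3: lower bound for $\cC$ and upper bound for $\cK$.}
If $\psi\in\cC$, then $Y(\psi,z)$ commutes with $\hat\g$ in case A and with
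$\hat\kk$ in case D. So $\cC$ is closed under $Y$, and hence so is $\gr\cC$. The
latter contains the coefficients of $Y(e^{u_{ai}},z)1^{\otimes n}$, which span
$\cP_u(u_{ai})$. By Lemma~\ref{product} it contains every $\cP_u(\xi)$.

If $w\in\cK$, then $(w,\psi_{ai})$ is regular, and so is
$(\bar w,e^{u_{ai}})$. By \eqref{reg} and Lemma~\ref{duality}, each charge
component of $\bar w$ lies in some $\cP_v(\xi)$ with $\xi\in Q^n$.

\emph{Step 4: lower bound for $\cK$.}
By Step~3,
\[
\gr\cK_a\subset\bigoplus_{\xi\in\alpha_a\otimes\Z^n}\cP_v(\xi).
\]
In case A the right side has the character \eqref{LP}. In case D its character
is the left side of \eqref{chain} for pair D with $k=n-1$, and this equals
$\sum_jq^{nj^2}/(q)_\infty$. In both cases we obtain the character of $\cK_a$,
so the inclusion is an equality.

Any $\xi\in Q^n$ with $\cP_v(\xi)\neq0$ is a sum of components
$\xi_a\in\alpha_a\otimes\Z^n$ with $\cP_v(\xi_a)\neq0$. Since $\gr\cK$ is closed
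under $Y$, Lemma~\ref{product} gives $\cP_v(\xi)\subset\gr\cK$.

\emph{Step 5: upper bound for $\cC$ in case D.}
Let $\phi\in\cC$, and let $Fe^\xi$ be a charge component of $\bar\phi$. The
vector $\phi$ is fixed by $\exp(\pi iZ_a)=\exp(\pi i\alpha_a)$, acting
diagonally. So $(\xi_1+\dots+\xi_n,\alpha_a)$ is even. It follows that
$m=(\xi,v)$ is an integer for each $v=v_{ai}$.

We have $2v\in Q^n$, so $\cP_v(2v)\subset\gr\cK$ by Step~4. Therefore
$(w,Fe^\xi)$ is regular for every $w\in\cP_v(2v)$. Consider the Laurent
polynomial
\[
f(y_1,y_2)=(y_1y_2)^mE^+(v,y_1)E^+(v,y_2)F .
\]
By \eqref{Y}, no Taylor coefficient of $f(z+z_1,z+z_2)$ in $z_1,z_2$ contains a
negative power of $z$. For a homogeneous part of $f$ of degree $j$, the
coefficients of order $s$ are multiples of $z^{j-s}$, so they vanish for $s>j$.
Hence $f$ is a polynomial. Its coefficient of $y_2^m$ is $y_1^mE^+(v,y_1)F$, and
Lemma~\ref{duality} gives $Fe^\xi\in\cP_u(\xi)$.
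\end{proof}

\section{Proof of the Identities}

Define an involution $\sigma$ of $M^{\otimes n}$ by
\[
\sigma(\phi_1\otimes\dots\otimes\phi_n)=
\begin{cases}
\theta\phi_n\otimes\dots\otimes\theta\phi_1&\text{in case A},\\
\phi_1\otimes\dots\otimes\phi_{n-1}\otimes\theta\phi_n&\text{in case D}.
\end{cases}
\]
It preserves $\cK$, $\cC$ and the height. On charges it acts by the diagram
symmetry $d_i\leftrightarrow d_{n-i}$ in case A, and
$d_{n-1}\leftrightarrow d_n$ in case D. We compute the graded traces of $1$ and
$\sigma$ in two ways.

\subsection*{The multiple series}

Take $n=2k+1$ or $n=2k$ in case A, and $n=k+1$ in case D. The $\sigma$-fixed
charges are, respectively,
\[
(\xi_1,\dots,\xi_k,0,-\xi_k,\dots,-\xi_1),\quad
(\xi_1,\dots,\xi_k,-\xi_k,\dots,-\xi_1),\quad
(\xi_1,\dots,\xi_k,0).
\]
For each of them $\sigma e^\xi=e^\xi$, because $\theta^2=1$ and $\theta1=1$.
Thus $\sigma$ merely permutes the tensor factors in Lemma~\ref{duality}. A fixed
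factor contributes $1/(q)_m$ to the trace, and an exchanged pair contributes
$1/(q^2;q^2)_m$.

For $\cK$, write $\xi=(\beta_1,\dots,\beta_n)$. Its coordinates in the basis $v$
are those of $\beta_i-\beta_{i+1}$ and, in case D, of $\beta_{n-1}+\beta_n$.
Proposition~\ref{gr} and Lemma~\ref{lead}(a) give
\begin{equation}\label{ferm}
\begin{aligned}
\Tr_\cK\sigma q^{L_0}&=S_k(b_{\rm T};q^2)&&\text{in case A with }n=2k+1,\\
\Tr_\cK\sigma q^{L_0}&=S_k(b_{\rm B};q^2)&&\text{in case A with }n=2k,\\
\Tr_\cK\sigma q^{L_0}&=S_k(b_{\rm C};q)&&\text{in case D},\\
\Tr_\cK q^{L_0}&=S_k(b_{\rm D};q)&&\text{in case D}.
\end{aligned}
\end{equation}

For $\cC$, write $\xi=\sum_i\lambda_i\otimes d_i$ with $\lambda_i\in P_+$. In
case A the trace of $\sigma q^{L_0}$ is the left side of \eqref{TBdual} at
$q^2$, with $p=h+n-2k$. In case D the traces of $q^{L_0}$ and $\sigma q^{L_0}$
are the left sides of \eqref{Ddual} and \eqref{Cdual}.

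Fixed charges vanish in the middle factor in case A with $n$ odd, and in the
last factor in case D. When computing the trace of $\sigma$ on $\cC$ we may
therefore replace that factor $M$ by $V$.

\subsection*{The theta series in case D}

By \eqref{index}, every simple factor of $\kk$ has shifted level
$n+h/2-1=\kappa$ with respect to the form of $\g$. For a class $\Gamma$ in
$\Lambda/Q_0^\vee$ put
\[
\cN_\Gamma(x)=\sum_{\gamma\in\Gamma}\sum_{w\in W(R_0)}\det(w)\,
x^{w(\rho_0+\kappa\gamma)}q^{\kappa|\gamma|^2/2+(\rho_0,\gamma)} .
\]
The Weyl--Kac formula \cite{Kac} gives
$\ch L^0=\cN_{Q_0^\vee}/(x^{\rho_0}\Delta)$.

For $\delta\in\Lambda$, let $\tau_s$ denote the operation
$f(x)\mapsto x^{s\delta}q^{s|\delta|^2/2}f(xq^\delta)$. Since
$L^\delta=T_\delta L^0$, we have $\ch L^\delta=\tau_n\ch L^0$. Completing the
square gives $\tau_\kappa\cN_{Q_0^\vee}=\cN_{\delta+Q_0^\vee}$. The
quasi-periodicity of the factors of $\Delta$, together with \eqref{index}, gives
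\[
\tau_{h/2-1}(x^{\rho_0}\Delta)=(-1)^{2(\rho_0,\delta)}x^{\rho_0}\Delta .
\]
Hence
$\ch L^\delta=(-1)^{2(\rho_0,\delta)}\cN_{\delta+Q_0^\vee}/(x^{\rho_0}\Delta)$.

Now let $x\to1$, using Weyl's dimension formula and $\dim\kk=N$. With
Lemma~\ref{K}(a) and \eqref{ferm}, this proves \eqref{C} and \eqref{D}.

The module $M^{\otimes n}$ is a direct sum of irreducible highest weight
$\hat\kk$-modules. By the Weyl--Kac formula, $\CT(\Delta\ch L)$ equals $1$ for
the vacuum module and $0$ for the others. Indeed, distinct points of the open
fundamental alcove lie in distinct free orbits of the affine Weyl group. The
traces of $xq^{L_0}$ on $M$ and of $\theta xq^{L_0}$ on $V$ are $\Theta$ and
$\Theta^-$. Since $\sigma$ commutes with $\hat\kk$, this proves \eqref{Ddual}
and \eqref{Cdual}.

\subsection*{The theta series in case A}

We use the twining character formula \cite{FSS,FRS}. For $\mu\in P_+$ with
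$\nu\mu=\mu$, put
\[
\cN^\mu_p(x)=\sum_{\gamma\in\Lambda}\sum_{w\in W^\nu}\det(w)\,
x^{w(\mu+\rho+p\gamma)-\rho}\,q^{p|\gamma|^2/2+(\mu+\rho,\gamma)} .
\]
Let $L_n(\mu)$ be the standard module of level $n$ and highest weight $\mu$.
Normalize $\nu$ and the degree to act trivially on its highest weight vector.
The formula states that
\begin{equation}\label{twine}
\Tr_{L_n(\mu)}\nu xq^{\deg}=\frac{\cN^\mu_{n+h}(x)}{\cN^0_h(x)},
\end{equation}
and that
\[
\cN_h^0(x)=\sum_{w\in W^\nu}\det(w)x^{w\rho-\rho}\cdot
\prod_{j\geq1}{\det}_\g(1-q^j\nu x).
\]

Set $\mu=0$ and $x=\exp(\pi is\rho)$, and let $s\to1$. By Weyl's denominator
formula for $R_1$, the ratio of the two sums over $W^\nu$ tends to $t(p\gamma)$,
where $p=n+h$. By \eqref{second}, $\nu x$ tends to a conjugate of $\theta$. Its
eigenvalues $1$ and $-1$ on $\g$ have multiplicities $N$ and $N+r$. Thus
\[
\Tr_{L_n}\theta q^{L_0}=\frac1{(q)_\infty^N(-q)_\infty^{N+r}}
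\sum_{\gamma\in\Lambda}t(p\gamma)\,q^{p|\gamma|^2/2+(\rho,\gamma)} .
\]

Permutations of the tensor factors act trivially on $L_n$, so $\sigma=\theta$
there. Only the $\h$-weight zero contributes to the trace. That weight space is
the tensor product of $\cK$ with the Fock space of the diagonal $\h$, and
$\theta$ has trace $(-q)_\infty^{-r}$ on the Fock space. Therefore
\[
\Tr_\cK\sigma q^{L_0}=\frac1{(q^2;q^2)_\infty^N}
\sum_{\gamma\in\Lambda}t(p\gamma)\,q^{p|\gamma|^2/2+(\rho,\gamma)} .
\]
By \eqref{ferm} this is \eqref{TB} with $q^2$ in place of $q$. The proof of
Theorem~\ref{main} is complete.

It remains to prove \eqref{TBdual}. Let $M'=M^{\otimes k}\otimes V\otimes
M^{\otimes k}$ if $n=2k+1$, and $M'=M^{\otimes2k}$ if $n=2k$. Put $p=h+n-2k$.
Take $\theta$ in the form \eqref{second}, and write $x'=x\exp(\pi i\rho)$.

A pair of factors exchanged by $\sigma$ contributes
$\Tr_M(\theta xq^{L_0})^2=\Theta(x^2;q^2)$. The middle factor, if present, is
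given by \eqref{twine} at level one. So
\[
\Tr_{M'}\sigma xq^{L_0}=\Theta(x^2;q^2)^k\,\frac{\cN_p^0(x')}{\cN_h^0(x')} .
\]

On the other hand, decompose $M'$ under $\hat\g$. The same trace is then
\[
\sum_{\mu=\nu\mu}B_\mu(q)\,\frac{\cN^\mu_{n+h}(x')}{\cN^0_h(x')},
\]
where the $B_\mu$ do not depend on $x$ and $B_0=\Tr_\cC\sigma q^{L_0}$. By the
alcove argument used above, $\CT\cN^\mu_{n+h}(x')=\delta_{\mu,0}$. Hence
\[
\Tr_\cC\sigma q^{L_0}=\CT\bigl(\Theta(x^2;q^2)^k\,\cN_p^0(x')\bigr).
\]
Expanding the right side and replacing $q^2$ by $q$ gives \eqref{TBdual}. This
completes the proof of Theorem~\ref{dual}.

\section{Discussion}

We have evaluated four families of Andrews--Gordon type, and their duals, for
every simply laced root system. We end with some consequences, and with the
limits of what has been proved.

\begin{itemize}
\item
By \eqref{ferm}, the character of the level-$k$ principal subspace, taken at
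$q^2$, is the trace of the Chevalley involution on the parafermion algebra of
level $2k+1$. This accounts for the modulus $2k+h+1$. The proof of \eqref{TB}
also applies at level one, where $\cK=\mathbb C$. It then gives a Macdonald-type
expansion of $(q)_\infty^N$, which is the case $k=0$ of family T.

\item
Identity \eqref{D} is a fermionic formula for the vacuum character of $\hat\kk$,
extended by its simple currents in $\Lambda$. Its quadratic form is built from
$\g$ and not from $\kk$. For example, $\mathfrak{so}_{16}$ at level $n$ is
described by the pair $({\rm E}_8,{\rm D}_n)$.

\item
The right sides of \eqref{C} and \eqref{D} are theta series of weight $N/2$ with
harmonic polynomial coefficients, divided by $\eta^N$, up to a power of $q$.
Their modular transformations can therefore be written down explicitly.

\item
For $(R,{\rm B}_k)$ and $(R,{\rm D}_{k+1})$ we have treated only the vacuum
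parity class. We have not evaluated sums with linear terms in the exponent. Nor
have we evaluated the nine pairs of two diagrams of type E, for which we know no
affine algebra that could replace $\hat\g$ or $\hat\kk$.

\item
Our proof does not produce Bailey pairs of type $R$ for the chain of
\cite{FFJMM}, although the uniform dependence on $k$ suggests that they exist.
It also does not give fermionic formulas for higher-rank cosets at general
fractional level. That analogue of the application described in \cite{SW}
remains open.
\end{itemize}

\end{document}
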